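\documentclass[12pt]{article}
\usepackage{geometry,amssymb,amsthm,amsmath}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{definition}[theorem]{Definition}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newcommand{\R}{\mathbb{R}}
\newcommand{\PP}{\mathbb{P}}
\newcommand{\A}{\mathcal{A}}
\newcommand{\HH}{\mathcal{H}}
\newcommand{\KK}{\mathcal{K}}
\newcommand{\Rz}{\mathcal{R}}
\DeclareMathOperator{\dv}{div}
\DeclareMathOperator{\re}{Re}
\title{Self-Similar Blowup for Navier-Stokes Systems with a Constant Viscosity Tensor}
\author{Claude}
\date{Autonomous unpublished manuscript}
\begin{document}
\maketitle
\begin{abstract}
We prove that the unmodified Navier-Stokes nonlinearity can produce a singularity, without an external force, against dissipation of any order $\alpha\in[1,5/4)$. We consider an incompressible fluid in $\R^3$ that transports finitely many additional fields and is coupled to them only through a constant, positive definite viscosity tensor. For each such $\alpha$ we find an isotropic tensor and smooth, compactly supported data whose solution blows up at exactly one point, with a backward self-similar profile in the sense of Leray. The exponent $5/4$ is sharp. For $\alpha=1$ the system is local and has the scaling, the Euclidean and Galilean symmetries, and a local energy identity of Navier-Stokes type. It is also an exact reduction of the incompressible Navier-Stokes equations on $\R^3\times\mathbb{T}^{n-3}$ with a constant anisotropic viscosity, which therefore blow up.
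\end{abstract}

\section{Introduction}
The unforced $\alpha$-dissipative Navier-Stokes equations for a velocity field $u$ and a pressure $p$ on $\R^3$ are
\begin{equation}\label{NS}
\partial_t u+(-\Delta)^\alpha u+(u\cdot\nabla)u+\nabla p=0,\qquad \dv u=0.
\end{equation}
The classical case is $\alpha=1$. Lions \cite{Li} proved global regularity for $\alpha\geq5/4$. For smaller $\alpha$ the energy is supercritical, and one has the partial regularity theorems of Caffarelli, Kohn, and Nirenberg \cite{CKN}, of Katz and Pavlovi\'c \cite{KP}, and of Colombo, De Lellis, and Massaccesi \cite{CDM}.

Much work has asked how much of the structure of Equation (\ref{NS}) is compatible with blowup. The model of Montgomery-Smith \cite{MS} and the complex solutions of Li and Sinai \cite{LS} have no energy bound. Scheffer's singular fields \cite{S} solve only an inequality. Plech\'a\v{c} and \v{S}ver\'ak \cite{PS} studied a local system with the Navier-Stokes scaling and energy estimate. They proved that its compactly supported radial data stay regular in dimensions up to four, and found numerical evidence of blowup in higher dimensions. Tao \cite{T} obtained blowup in $\R^3$, with the energy identity, by averaging the nonlinearity. Our starting point is the paper \cite{C} of Coiculescu. It shows that for $1<\alpha<5/4$ an averaged equation blows up even though it obeys the Katz-Pavlovi\'c bound on the singular set. The nonlinearities in \cite{T} and \cite{C} are built from wavelets centered at one point. They are neither local nor translation invariant, and no local energy identity is available for them.

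For Equation (\ref{NS}) itself with $\alpha=1$, OpenAI \cite{OA} recently constructed a singularity in the presence of a smooth force, and Lei and Ren \cite{LR} simplified the proof. According to Section 1.3 of \cite{LR}, Alp\"oge and Buckmaster have announced an unforced singularity with a \emph{discretely} self-similar profile; we have not seen their proof. The exactly self-similar singularities proposed by Leray \cite{Le} were excluded by Ne\v{c}as, R\r{u}\v{z}i\v{c}ka, and \v{S}ver\'ak \cite{NRS} and by Tsai \cite{Ts}, using a maximum principle for the head pressure.

We leave the nonlinearity untouched, use no force, and treat the whole range $1\le\alpha<5/4$. Instead we let the viscosity be a constant tensor. Let $U:\R^3\times[0,T)\to\R^n$, and let $u$ denote its first three components. A \textbf{viscosity tensor} is a family of constant real $n\times n$ matrices $A^{jk}$, $1\le j,k\le3$, such that for some $c>0$
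\begin{equation}\label{POS}
\sum_{j,k}(A^{jk}P_k)\cdot P_j\geq c\sum_j|P_j|^2\qquad\text{for all }P_1,P_2,P_3\in\R^n.
\end{equation}
We put $\A=-(-\Delta)^{\alpha-1}\sum A^{jk}\partial_j\partial_k$ and study
\begin{equation}\label{SYS}
\partial_tU+\A U+(u\cdot\nabla)U+(\nabla p,0)=0,\qquad \dv u=0.
\end{equation}
If $A^{jk}=\delta_{jk}I$, this is Equation (\ref{NS}) together with $n-3$ passive scalars. For every tensor, the system dissipates energy and is invariant under translations, Galilean transformations, and the scaling $\lambda^{2\alpha-1}U(\lambda x,\lambda^{2\alpha}t)$. We call the tensor \textbf{isotropic} if the last $n-3$ components can be grouped into tensor fields on $\R^3$ so that the system is also $O(3)$-invariant. When $\alpha=1$, smooth solutions satisfy the local energy identity
$$\partial_t\tfrac12|U|^2+\dv\big((\tfrac12|U|^2+p)u\big)+\sum(A^{jk}\partial_kU)\cdot\partial_jU=\sum\partial_j(U\cdot A^{jk}\partial_kU).$$
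Let $S_T$ be the set of $x$ such that $U$ is unbounded in every backward neighborhood of $(x,T)$. Throughout, $a=1-\frac1{2\alpha}$. Our main result is:

\begin{theorem}\label{MAIN}
Let $1\le\alpha<5/4$. There exist $n$, an isotropic viscosity tensor, and $U_0\in C_c^\infty(\R^3;\R^n)$ with $\dv u_0=0$, such that the solution of Equation (\ref{SYS}) lies in $C([0,1);H^s)$ for every $s$ and
\begin{equation}\label{CONV}
(1-t)^aU\big((1-t)^{\frac1{2\alpha}}y,t\big)\longrightarrow\bar U(y)\quad\text{uniformly in $y$ as }t\to1,
\end{equation}
where $\bar u\neq0$. In particular the velocity blows up at time $1$. Moreover, $S_1=\{0\}$.
\end{theorem}

The upper bound on $\alpha$ is sharp: for $\alpha\geq5/4$ every system of the form (\ref{SYS}) is globally regular (Proposition \ref{LIONS}). The heart of Theorem \ref{MAIN} is the construction of $\bar U$. Let $\PP$ be the Leray projection, acting on the first three components, and let
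$$\Lambda=(-\Delta)^\alpha,\qquad L=a+\tfrac1{2\alpha}\,y\cdot\nabla.$$

\begin{definition}
A \textbf{profile} is a map $\bar U:\R^3\to\R^n$ with integrable Fourier transform such that $\dv\bar u=0$ and $L\bar U+\PP(\A\bar U+\bar u\cdot\nabla\bar U)=0$.
\end{definition}

A profile is continuous and tends to zero at infinity, and $(1-t)^{-a}\bar U\big(x(1-t)^{-1/(2\alpha)}\big)$ solves Equation (\ref{SYS}).

\begin{theorem}\label{PROFILE}
Let $1\le\alpha<5/4$. For some $n$ and some isotropic viscosity tensor there is a profile whose velocity $\bar u$ is axisymmetric and nonzero.
\end{theorem}

When $\alpha=1$, we may regard $U$ as a velocity field on $\R^3\times\mathbb{T}^{n-3}$ that does not depend on the periodic variables. Setting $A^{jk}=\delta_{jk}I$ when $j>3$ or $k>3$, we obtain:

\begin{corollary}
For some $n$ there is a constant, positive definite tensor $(A^{jk})_{j,k\le n}$ for which the unforced incompressible Navier-Stokes equations
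$$\partial_tU+(U\cdot\nabla)U+\nabla p=\sum_{j,k=1}^nA^{jk}\partial_j\partial_kU,\qquad\dv U=0$$
on $\R^3\times\mathbb{T}^{n-3}$ have a solution with smooth, compactly supported data that blows up in finite time.
\end{corollary}

Thus locality, the symmetries, the local energy identity, and the exact form of the nonlinearity together do not exclude Leray's scenario. Neither does any bound on the dimension of the singular set. To our knowledge, no unforced blowup was previously known for $1<\alpha<5/4$ in an energy-dissipating system on $\R^3$ with the true transport nonlinearity and the scaling of Equation (\ref{NS}).

We do not prove blowup for the scalar viscosity in Equation (\ref{NS}). Our $n$ comes from a compactness argument and is not explicit. Our tensor is not symmetric: it has a skew part, of the kind known as odd viscosity \cite{Av}. The blowup is shown to be stable only up to finite codimension.

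The idea of the proof is as follows. Let $V$ be a flow that swirls around an axis. A complex scalar with imaginary diffusivity $-i\kappa$, transported by $V$, has a localized steady state when $\kappa$ is an eigenvalue of the self-adjoint operator $-i\Lambda^{-1}V\cdot\nabla$. A self-similarly shrinking copy of this state loses energy precisely when $\alpha<5/4$. Consequently, if the swirl is fast, the state persists as a self-similar scalar whose diffusivity has \emph{positive} real part. There are infinitely many eigenvalues, and finitely many of these scalars suffice to synthesize a good approximation of $V$ itself. Schauder's theorem then makes the synthesis exact, and the fixed point selects the viscosity tensor.

Some of the ingredients have precedents. Mooney \cite{M} used complex coefficients to produce self-similar singularities of linear parabolic equations; his coefficients are prescribed and are themselves singular. Self-similar profiles have been obtained from solitons for slightly supercritical Schr\"odinger equations, see \cite{BMR}. Treating a coupling constant as an eigenvalue is the Birman-Schwinger principle.

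In Section 2 we prove Theorem \ref{PROFILE}, assuming an approximation result that is established in Section 3. In Section 4 we deduce Theorem \ref{MAIN}. Section 5 contains the technical lemmas, which we use freely before then.

\section{The Self-Similar Profile}
Fix $1\le\alpha<5/4$. We write $f(y)=\int e^{iy\cdot\xi}\hat f(\xi)\,d\xi$ and $\langle f,g\rangle=\int f\bar g$. For real $s$ and an integer $k\ge0$, let $W^s_k$ be the Banach space with norm
$$\|f\|_{s,k}=\sum_{|\beta|\le k}\int\langle\xi\rangle^s|\partial^\beta\hat f(\xi)|\,d\xi .$$
Here $s$ measures smoothness and $k$ measures decay: $|f(y)|\le C\langle y\rangle^{-k}\|f\|_{0,k}$. We abbreviate
$$W=W^0_0,\qquad\|f\|=\|f\|_{0,0},\qquad Y=W^{1/4}_{41}.$$
For divergence-free $v\in W$ and $f\in W$, the expression $v\cdot\nabla f$ means $\dv(vf)\in W^{-1}_0$.

\subsection{A Compact Set of Swirls}
Let $(\rho,\theta,y_3)$ be cylindrical coordinates and let $O_\theta$ be the rotation about the $y_3$-axis. A function has \textbf{charge} $k$ if $f(O_\theta y)=e^{ik\theta}f(y)$; its Fourier transform then has the same charge. We fix an odd integer $\ell\geq101$, large enough for Lemma \ref{CHARGE}. If $v$ is axisymmetric, then $v\cdot\nabla$ preserves charge. A \textbf{swirl} is a real field $V=V^\theta(\rho,y_3)e_\theta$ in $W$. It is divergence-free, and
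\begin{equation}\label{SWIRL}
V\cdot\nabla f=i\ell\rho^{-1}V^\theta f\qquad\text{if $f$ has charge }\ell.
\end{equation}
Let $\Rz_j=\partial_j(-\Delta)^{-1/2}$, $\Rz_-=\Rz_1-i\Rz_2$, and $\Rz^\perp=(-\Rz_2,\Rz_1,0)$. Since $\Rz_-$ lowers the charge by one,
$$\mathcal{P}\psi:=\re\big(\Rz^\perp\Rz_-^\ell\psi\big)$$
is a swirl whenever $\psi\in W$ has charge $\ell$. By Lemma \ref{CHARGE}, the map $\mathcal P$ is bounded on such functions both in $W$ and in $Y$, say with norm at most $C_0$.

Lemma \ref{SEED} provides a nonzero $\phi\in C_c^\infty$ of charge $\ell$, supported away from the axis, with the following property. If
$$\psi_0=\Lambda^{-1}\phi\in Y,\qquad V_0=\mathcal P\psi_0,$$
then $V_0$ does not vanish anywhere on $\operatorname{supp}\phi$. Let $\KK$ be the closure in $W^0_{40}$ of the set of swirls $V$ with $\|V-V_0\|_Y\le\delta$. We take $\delta>0$ so small that $|V|\geq c>0$ on $\operatorname{supp}\phi$ for all $V\in\KK$. By Lemma \ref{WIENER}, $\KK$ is a compact convex subset of $W^0_{40}$.

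Let $\mathcal B$ be the set of real, axisymmetric, divergence-free fields $Z$ with $\|Z\|\le1$. Self-similar fields have slowly decaying tails. To accommodate them we use, for $R\geq1$ and $f$ of charge $\ell$, the norm
$$[f]_R=\inf\big\{\|f_1\|_Y+R^2\|f_2\|:\ f=f_1+f_2,\ \text{both of charge }\ell\big\}.$$

\subsection{Self-Similar Passive Scalars}
For $\re\nu>0$ let $G_\nu:W^{-2\alpha}_0\to W$ be the right inverse of $\nu\Lambda+L$ from Lemma \ref{RES}. Let $v\in W$ be real, axisymmetric, and divergence-free. By Lemmas \ref{WIENER} and \ref{RES}, the operator $G_\nu\,v\cdot\nabla$ is compact on $W$, and its norm is small when $\re\nu$ is large. We restrict it to functions of charge $\ell$. By the analytic Fredholm theorem,
$$T_v(\nu)=(I+G_\nu\,v\cdot\nabla)^{-1}G_\nu$$
is meromorphic in the right half-plane, and $z=T_v(\nu)F$ solves
\begin{equation}\label{PENCIL}
(\nu\Lambda+L+v\cdot\nabla)z=F.
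\end{equation}
We call $\nu$ \textbf{regular} for $v$ if the inverse exists. We consider finite sums
\begin{equation}\label{CONTOUR}
\psi=\sum_k\frac1{2\pi i}\oint_{\Gamma_k}T_v(\nu)F_k\,d\nu,
\end{equation}
where the $\Gamma_k$ are circles of regular points in the right half-plane and the $F_k\in W$ have charge $\ell$.

\begin{lemma}\label{SCALARS}
If $\psi$ has the form (\ref{CONTOUR}), then $\psi=\sum_{j=1}^qc_j\Psi_j$ for some $c_j\in\mathbb C$ and $\Psi_j\in W$ that satisfy
$$(L+v\cdot\nabla)\Psi+N\Lambda\Psi=0,$$
where $N$ is a constant matrix and $N+N^*$ is positive definite.
\end{lemma}
\begin{proof}
Consider one circle $\Gamma$ and put $\Psi_j=\oint_\Gamma\nu^{j-1}T_v(\nu)F\,d\nu$. Equation (\ref{PENCIL}) gives $(L+v\cdot\nabla)\Psi_j+\Lambda\Psi_{j+1}=0$. Choose a monic polynomial $Q$ of degree $q\geq1$, with all its roots inside $\Gamma$, such that $Q(\nu)T_v(\nu)F$ is holomorphic there. Cauchy's theorem expresses $\Psi_{q+1}$ in terms of $\Psi_1,\dots,\Psi_q$, and the system closes with the companion matrix of $Q$.

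For several circles, take the direct sum. The resulting matrix has its spectrum in the right half-plane. After a change of basis it is triangular with arbitrarily small off-diagonal entries, and then $N+N^*>0$.
\end{proof}

The next proposition is proved in Section 3. It says that every fast flow close to a multiple of a swirl in $\KK$ carries enough such scalars to approximate $\psi_0$.

\begin{proposition}\label{APPROX}
Let $\eta>0$. There is $R_0$ such that for all $R\geq R_0$ and $V\in\KK$ there are finitely many $\Gamma_k$ and $F_k$ with the following properties. For every $Z\in2\mathcal B$, the circles are regular for $v=RV+R^{-1}Z$, and the function $\psi$ in Equation (\ref{CONTOUR}) satisfies $[\psi-\psi_0]_R<\eta$. The map $Z\mapsto\psi$ is continuous from $2\mathcal B$ to $W$ and has precompact range.
\end{proposition}

\subsection{The Fixed Point}
Take $\eta=\min(\delta,\frac12)/C_0$. Fix $R\geq R_0$ so large that
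$$\mathcal C=\KK+R^{-2}\mathcal B$$
does not contain zero. This is a closed, bounded, convex subset of $W$. Since $\KK$ is compact, finitely many open balls of radius $2R^{-2}$ in $W$, with centers $V_i\in\KK$, cover $\mathcal C$. If $V\in\mathcal C$ lies in the ball around $V_i$, then $RV=RV_i+R^{-1}Z$ with $Z\in2\mathcal B$.

We apply Proposition \ref{APPROX} at each center and glue with a partition of unity on $\mathcal C$. The result is a continuous map $V\mapsto\psi(V)$ from $\mathcal C$ to $W$ with precompact range. Each $\psi(V)$ has the form (\ref{CONTOUR}) for $v=RV$, and $[\psi(V)-\psi_0]_R<\eta$.

We now imitate $\mathcal P$ by a chain of very viscous fields. Let $h=(\ell-1)/2$ and $\mu>0$. Given $V\in\mathcal C$, put $v=RV$ and $\chi_0=R\psi(V)$, and solve successively
\begin{equation}\label{CHAIN}
\begin{aligned}
\chi_j+G_\mu(v\cdot\nabla\chi_j)&=\mu G_\mu\Lambda\,\Rz_-^2\chi_{j-1},\qquad1\le j\le h,\\
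u+G_\mu\PP(v\cdot\nabla u)&=\mu G_\mu\Lambda\re\big(\Rz^\perp\Rz_-\chi_h\big).
\end{aligned}
\end{equation}
By Lemma \ref{RES}, the operators $G_\mu\,v\cdot\nabla$ and $G_\mu\PP\,v\cdot\nabla$ have norm $O(\mu^{-1/(2\alpha)})$ on $W$, uniformly on $\mathcal C$. For large $\mu$ the equations are therefore solved by uniformly convergent Neumann series. By Lemma \ref{WIENER}(c) and induction, each term of these series is a continuous function of $V$ with precompact range. The same is then true of
$$\Phi(V):=u/R.$$
The function $\chi_j$ has charge $\ell-2j$, so $\Phi(V)$ is real, axisymmetric, and divergence-free.

As $\mu\to\infty$, the operators $\mu G_\mu\Lambda$ stay bounded on $W$ and converge strongly to the identity, hence uniformly on precompact sets. Thus $\Phi(V)-\mathcal P\psi(V)\to0$ in $W$, uniformly on $\mathcal C$. We fix $\mu$ so that this difference has norm at most $\frac12R^{-2}$.

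Write $\psi(V)=\psi_0+f_1+f_2$ with $\|f_1\|_Y+R^2\|f_2\|<\eta$. Then $V_0+\mathcal Pf_1\in\KK$ and $\|\Phi(V)-V_0-\mathcal Pf_1\|\le R^{-2}$. Hence $\Phi$ maps $\mathcal C$ into itself, and Schauder's theorem gives a fixed point. At the fixed point,
$$u=v=RV\neq0.$$

\subsection{The Viscosity Tensor}
\begin{proof}[Proof of Theorem \ref{PROFILE}]
At the fixed point, write $\chi_0=\sum c_k\Psi_k$ as in Lemma \ref{SCALARS}. Let $\dv$ act on the first index of a tensor field, and set $\mathcal D=(-\Delta)^{\alpha-1}\dv\dv$. Let $e=(1,-i,0)$, and let $J$ be the constant matrix with $\dv(fJ)=(-\partial_2f,\partial_1f,0)$. For any constant tensor $t$ we have
$$\mathcal D(f\,e\otimes e\otimes t)=(\Lambda\Rz_-^2f)\,t,\qquad\mathcal D(f\,e\otimes J)=\Lambda\Rz^\perp\Rz_-f.$$
For $\epsilon>0$ define complex tensor fields
$$X_j=(\mu/\epsilon)^{h+1-j}\chi_j\,e^{\otimes(\ell-2j)}\otimes J,\qquad\Xi_k=(\mu/\epsilon)^{h+1}\Psi_k\,e^{\otimes\ell}\otimes J,$$
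so that $X_0=\sum c_k\Xi_k$. Applying $\mu\Lambda+L$ to Equation (\ref{CHAIN}) and using $v=u$, we get
\begin{equation}\label{FINAL}
\begin{aligned}
Lu+\PP(u\cdot\nabla u)+\mu\Lambda u-\epsilon\re\mathcal DX_h&=0,\\
LX_j+u\cdot\nabla X_j+\mu\Lambda X_j-\epsilon\mathcal DX_{j-1}&=0,\qquad1\le j\le h,\\
L\Xi+u\cdot\nabla\Xi+N\Lambda\Xi&=0.
\end{aligned}
\end{equation}
Let $\bar U$ consist of $u$ and the real and imaginary parts of the components of $X_1,\dots,X_h$ and $\Xi$. The terms involving $\Lambda$ and $\mathcal D$ define an operator $\A$ of the required form. When $\epsilon=0$ its coefficients satisfy Equation (\ref{POS}), because $\mu>0$ and $N+N^*>0$. They therefore satisfy it for small $\epsilon>0$.

The operator $\mathcal D$ commutes with the action of $O(3)$ on tensor fields, while $N$ and the $c_k$ do not act on tensor indices. So the viscosity tensor is isotropic. Since $\Lambda u$ and $\mathcal DX_h$ are divergence-free, Equation (\ref{FINAL}) says that $\bar U$ is a profile.
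\end{proof}

\section{Estimates for the Passive Scalars}
This section is devoted to Proposition \ref{APPROX}. All scalar unknowns in it have charge $\ell$.

\subsection{Steady States}
Let $\HH$ be the space of functions of charge $\ell$ in $\dot H^\alpha(\R^3)$, with inner product $\langle\Lambda f,g\rangle$. For $V\in\KK$ define
$$K_Vf=-i\Lambda^{-1}(V\cdot\nabla f).$$
Since $1\le\alpha<5/4$, splitting at $|\xi|=1$ shows that
\begin{equation}\label{SPLIT}
\big\||\xi|g\big\|_{L^1+L^2}\le C\big\||\xi|^\alpha g\big\|_{L^2}.
\end{equation}
Also, $L^1+L^2\subset L^1(\langle\xi\rangle^{-5/3}d\xi)$. By Young's inequality, $V\cdot\nabla$ therefore maps $\HH$ to $W^{-5/3}_{40}$. By Lemma \ref{WIENER} it maps $W^0_j$ to $W^{-1}_{j+40}$. Lemma \ref{CHARGE} now gives bounded maps
\begin{equation}\label{KMAP}
K_V:\HH\to W^{1/3}_{37},\qquad K_V:W^0_j\to W^1_{j+37}\quad(j\le40),\qquad K_V^2:\HH\to W^1_{74},
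\end{equation}
with bounds that are uniform on $\KK$. Next, $\langle\Lambda K_Vf,g\rangle=-i\langle V\cdot\nabla f,g\rangle$ is a Hermitian form. Since $\nabla f\in L^\infty+L^2$, it is bounded by
$$C\|V\|_{0,40}\,\|f\|_\HH\,\|\langle y\rangle^{-20}g\|_{L^2}.$$
By the Sobolev and Rellich theorems, $K_V$ is compact and self-adjoint on $\HH$. It depends continuously on $V\in\KK$ in operator norm.

A \textbf{steady state} is an eigenfunction $w\in\HH$ with eigenvalue $\kappa\neq0$. By Equation (\ref{KMAP}),
\begin{equation}\label{EIG}
w\in W^1_{74},\qquad\Lambda w=-i\kappa^{-1}V\cdot\nabla w\in W^0_{74},
\end{equation}
with bounds that depend only on $\|w\|_\HH$ and a lower bound for $|\kappa|$.

\subsection{Completeness of the Steady States}
\begin{proposition}\label{COMPLETE}
For every $V\in\KK$, the function $\psi_0$ belongs to the closure $\mathcal S$ in $Y$ of the span of the steady states.
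\end{proposition}
\begin{proof}
Write $K=K_V$. The spectral theorem and Equation (\ref{KMAP}) give $K^2\HH\subset\mathcal S$. We claim that $Kg\in\mathcal S$ for every $g\in C_c^\infty$ of charge $\ell$. For $t>0$ let $z_t=(I+itK)^{-1}g$. Then
$$Kg-Kz_t=itK^2z_t\in\mathcal S,\qquad\|Kz_t\|_\HH\le2t^{-1}\|g\|_\HH.$$
The space $W^{1/3}_{42}$ embeds compactly in $Y$. The claim therefore follows if $Kz_t$ stays bounded in $W^{1/3}_{42}$ as $t\to\infty$.

Since $z_t=g-itKz_t$, Equation (\ref{KMAP}) gives $z_t\in W^1_{74}$, and
$$\Lambda z_t+tV\cdot\nabla z_t=\Lambda g.$$
In particular, using Lemma \ref{CHARGE} for $\Lambda g$, both $\langle y\rangle^5z_t$ and $\langle y\rangle^5\Lambda z_t$ lie in $L^2$. We pair the equation with $|y|^{2j}z_t$, where $0\le j\le5$, and take real parts. The transport term drops out by Equation (\ref{SWIRL}). Plancherel's theorem yields
$$\re\int\nabla^j(|\xi|^{2\alpha}\hat z_t)\cdot\overline{\nabla^j\hat z_t}=\re\int\nabla^j(|\xi|^{2\alpha}\hat g)\cdot\overline{\nabla^j\hat z_t}.$$
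Applying Equation (\ref{COMM}) to both sides, we obtain
$$\big\||\xi|^\alpha\nabla^j\hat z_t\big\|_{L^2}\le3\big\||\xi|^\alpha\nabla^j\hat g\big\|_{L^2}.$$
By Equations (\ref{LEIB}) and (\ref{SPLIT}), the derivatives of $\xi\hat z_t$ of order at most five are bounded in $L^1+L^2$. Hence $V\cdot\nabla z_t$ is bounded in $W^{-5/3}_{45}$, and $Kz_t$ is bounded in $W^{1/3}_{42}$. This proves the claim.

Since $V$ does not vanish on $\operatorname{supp}\phi$, the function $g=\rho\phi/(\ell V^\theta)$, extended by zero, is continuous and has charge $\ell$. Let $g_\epsilon$ be its radial mollifications. By Equation (\ref{SWIRL}), $-iV\cdot\nabla g_\epsilon\to\phi$ uniformly, with supports in a fixed ball. The convergence then holds in $W^{-5/3}_{44}$, so $Kg_\epsilon\to\psi_0$ in $Y$.
\end{proof}

\subsection{From Steady States to Self-Similar States}
\begin{proof}[Proof of Proposition \ref{APPROX}]
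Suppose the conclusion fails for some $R_m\to\infty$ and $V_m\in\KK$. We pass to subsequences freely, and may assume that $V_m\to V$ in $\KK$.

Let $\kappa\neq0$ be an eigenvalue of $K_V$, with eigenspace $E$. Since $K_{V_m}\to K_V$, there are orthonormal eigenfunctions $w_{m,j}$ of $K_{V_m}$, with eigenvalues $\kappa_{m,j}\to\kappa$, that converge in $\HH$ to an orthonormal basis $(w_j)$ of $E$. We shall find a circle for each large $m$ such that, with $F=\Lambda w_1$, the regularity, continuity, and compactness assertions hold and
\begin{equation}\label{GOAL}
\sup_{Z\in2\mathcal B}[\psi-w_1]_{R_m}\to0.
\end{equation}
The same argument applies to every $w_j$. By Proposition \ref{COMPLETE}, finitely many eigenspaces suffice to approximate $\psi_0$ within $\eta/2$ in $Y$. Summing the corresponding integrals then gives a contradiction.

\medskip
\emph{Step 1: the circle.} We may assume that $R_m(\kappa_{m,j}-\kappa_{m,1})\to d_j\in[-\infty,\infty]$ for each $j$. Let $\mathcal I$ be the set of $j$ with $d_j$ finite, so that $1\in\mathcal I$. Define the matrix
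$$M_{jk}=-\langle Lw_k,w_j\rangle-id_j\delta_{jk},\qquad j,k\in\mathcal I.$$
For $z=\sum_{j\in\mathcal I}\zeta_jw_j$, integration by parts gives
\begin{equation}\label{SIGN}
\re\,(M\zeta\cdot\bar\zeta)=-\re\langle Lz,z\rangle=\frac{5-4\alpha}{4\alpha}\|z\|_{L^2}^2.
\end{equation}
Since $\alpha<5/4$, the spectrum of $M$ lies in the open right half-plane. Let $\Gamma$ be a circle in that half-plane which encloses the spectrum. Our circle is $\Gamma_m=\Gamma-iR_m\kappa_{m,1}$. For $b\in\Gamma$ put
$$z(b)=\sum_{j\in\mathcal I}\big((b-M)^{-1}\big)_{j1}w_j,\qquad\text{so that}\qquad\frac1{2\pi i}\oint_\Gamma z(b)\,db=w_1.$$
Below, $b_m\in\Gamma$ is any sequence with a limit $b$. We write $R=R_m$, $\nu=b_m-iR\kappa_{m,1}$, and $G=G_\nu$. The symbol $O_k$ denotes a sequence bounded in $W^1_k$, and $O(R^{-j})$ refers to the norm of $W$. Since $|\nu|$ is comparable to $R$, Lemma \ref{EXPAND} says that
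\begin{equation}\label{GAIN}
RGF_m=O_{k-16}+O(R^{-3})\quad\text{if $F_m$ is bounded in }W^{-1}_k,\quad16\le k\le\ell.
\end{equation}

\medskip
\emph{Step 2: the limit.} Suppose that $z_m$ is bounded in $W$, that $F_m\to c\Lambda w_1$ in $W^{-2\alpha}_0$, and that
\begin{equation}\label{ZEQ}
z_m+RG(V_m\cdot\nabla z_m)=GF_m.
\end{equation}
We claim that $z_m\to c\,z(b)$ in $W$.

By Equations (\ref{GBOUND}), (\ref{EIG}), and (\ref{GAIN}), we have $GF_m\to0$ and $z_m=O_{24}+o(1)$. So $z_m$ is precompact in $W$. Let $z$ be a limit point. We apply $\nu\Lambda+L$ to Equation (\ref{ZEQ}), divide by $R$, and pass to the limit in distributions. This gives $i\kappa\Lambda z=V\cdot\nabla z$, that is, $K_Vz=\kappa z$. By Equation (\ref{KMAP}), $z\in W^1_{74}$. Thus $z$ and $\Lambda z$ lie in $L^2$, and $z=\sum\zeta_jw_j\in E$.

By Equation (\ref{EIG}), the functions $w_{m,j}$, $\Lambda w_{m,j}$, and $L^*w_{m,j}$ are bounded by $C\langle y\rangle^{-73}$. We may therefore pair the differential equation for $z_m$ with $w_{m,j}$:
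$$\big(b_m+iR(\kappa_{m,j}-\kappa_{m,1})\big)\langle z_m,\Lambda w_{m,j}\rangle+\langle z_m,L^*w_{m,j}\rangle=\langle F_m,w_{m,j}\rangle.$$
The three pairings converge to $\zeta_j$, $\langle Lz,w_j\rangle$, and $c\delta_{1j}$. For $j\notin\mathcal I$ this forces $\zeta_j=0$. For $j\in\mathcal I$ it gives $((b-M)\zeta)_j=c\delta_{1j}$. The claim follows.

\medskip
\emph{Step 3: regularity and compactness.} By Step 2 with $c=0$, there is no sequence of solutions with $\|z_m\|=1$ and $F_m\to0$. By the Fredholm alternative, $\Gamma_m$ is thus regular for $RV_m$ when $m$ is large. Moreover, $T=T_{RV_m}(\nu):W^{-2\alpha}_0\to W$ is bounded uniformly in $m$ and $\nu\in\Gamma_m$. For $v=RV_m+R^{-1}Z$ with $Z\in2\mathcal B$, the circle is then also regular, and
$$T_v(\nu)=\sum_{k\geq0}\big(-R^{-1}T\,Z\cdot\nabla\big)^kT$$
is uniformly bounded. Apply this series to $\Lambda w_1$. By Lemma \ref{WIENER}(c) and induction, each term is a continuous function of $(\nu,Z)$ with precompact range. This proves the continuity and compactness assertions.

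\medskip
\emph{Step 4: the strong norm.} Let $Z_m\in2\mathcal B$ be arbitrary, and let $z_m=T_v(\nu)\Lambda w_1$ for the corresponding $v$. Then $z_m$ is bounded in $W$, and
$$z_m=G\Lambda w_1-RG(V_m\cdot\nabla z_m)-R^{-1}G(Z_m\cdot\nabla z_m).$$
By Step 2, $z_m\to z(b)$ in $W$. Suppose we know that
$$z_m=O_{24}+O(R^{-j})$$
for some $j\in\{0,1,2\}$. Then $V_m\cdot\nabla z_m$ is a bounded sequence in $W^{-1}_{64}$ plus $R^{-j}$ times a bounded sequence in $W^{-1}_{40}$. The same holds for $Z_m\cdot\nabla z_m$, with the spaces $W^{-1}_{24}$ and $W^{-1}_0$. Equations (\ref{GAIN}) and (\ref{GBOUND}) give
$$z_m=O_{48}+R^{-j}O_{24}+R^{-2}O_8+O(R^{-j-1}).$$
The supposition is true for $j=0$, hence for $j=1$, and hence for $j=2$. We conclude that
$$z_m=O_{48}+R^{-2}O_8+O(R^{-3}).$$

The first term is precompact in $Y$ and tends to $z(b)$ in $W$, so it tends to $z(b)$ in $Y$. The sequence $O_8$ is precompact in $W$. It can therefore be approximated in $W$, to any accuracy, by finitely many elements of $Y$ of charge $\ell$. This shows that $[R^{-2}O_8]_R\to0$. The last term also tends to zero in $[\,\cdot\,]_R$. Thus $[z_m-z(b)]_R\to0$. Since $b_m$ and $Z_m$ were arbitrary, the convergence is uniform on $\Gamma\times2\mathcal B$. Integrating over $\Gamma$ gives Equation (\ref{GOAL}).
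\end{proof}

\section{Blowup and the Singular Set}
We fix the tensor and the profile from Theorem \ref{PROFILE} and prove Theorem \ref{MAIN}.

\subsection{Compactly Supported Data}
Let $X$ be the space of $\R^n$-valued $U\in W$ with $\dv u=0$. By Equation (\ref{POS}), the symbol of $e^{-t\PP\A}\PP$ has norm at most $e^{-ct|\xi|^{2\alpha}}$. We write Equation (\ref{SYS}) as
\begin{equation}\label{MILD}
U(t)=e^{-t\PP\A}U_0-\int_0^te^{-(t-\tau)\PP\A}\PP\dv(u\otimes U)(\tau)\,d\tau.
\end{equation}
For $t\le1$ and $s\in\{0,\frac12\}$, the operator $e^{-t\PP\A}\PP\dv$ maps $W^{-s}_0$ to $X$ with norm at most $Ct^{-(1+s)/(2\alpha)}$. This is integrable in $t$, and $W$ is an algebra. So Equation (\ref{MILD}) is locally well posed in $X$, and solutions depend smoothly on their data on compact intervals of existence. The self-similar solution satisfies Equation (\ref{MILD}) with $U_0=\bar U$, as one sees by taking Fourier transforms.

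For $U_0$ near $\bar U$ define
$$\mathcal F(U_0)(y)=2^{1-2\alpha}U\big(y/2,\,1-2^{-2\alpha}\big).$$
Then $\mathcal F(\bar U)=\bar U$. Dilations are isometries of $X$, so the first term in Equation (\ref{MILD}) contributes to $D\mathcal F(\bar U)$ an operator of norm at most $\frac12$. The integral contributes a compact operator. Indeed, by Lemma \ref{WIENER}(c), the products of the self-similar solution with a bounded family of linearized solutions lie in a compact subset of $W^{-1/2}_0$.

Hence for some $r\in(\frac12,1)$, the spectrum of $D\mathcal F(\bar U)$ misses the circle of radius $r$. We get a splitting $X=X_s\oplus X_u$, with projections $\Pi_s$ and $\Pi_u$, where the part $X_u$ outside the circle is finite-dimensional. We now follow Irwin's proof \cite{I} of the stable manifold theorem. On sequences in $X$ with norm $\sup_jr^{-j}\|x_j\|$, consider the map
$$(x_j)_{j\geq0}\mapsto\Big(\Pi_sx_0,\ \big(\bar U+x_{j+1}-\mathcal F(\bar U+x_j)\big)_{j\geq0}\Big).$$
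It is $C^1$ near zero. Its derivative at zero is invertible: one solves the linear recursion forward in $X_s$ and backward from infinity in $X_u$. The inverse function theorem gives a $C^1$ map $\gamma$ from a neighborhood of $0$ in $X_s$ to $X_u$, with $\gamma(0)=0$ and $D\gamma(0)=0$, such that $\mathcal F^j(U_0)\to\bar U$ whenever
\begin{equation}\label{STABLE}
\Pi_u(U_0-\bar U)=\gamma\big(\Pi_s(U_0-\bar U)\big).
\end{equation}

The subspace $X\cap C_c^\infty$ is dense in $X$. To see this, approximate $u$ by a divergence-free field with Fourier transform in $C_c^\infty(\R^3\setminus\{0\})$, and cut off its Schwartz vector potential. We may thus choose a subspace $X_1\subset X\cap C_c^\infty$ that $\Pi_u$ maps isomorphically onto $X_u$. Take $U'\in X\cap C_c^\infty$ close to $\bar U$. By the implicit function theorem, some $U_0\in U'+X_1$ satisfies Equation (\ref{STABLE}).

By scaling, the solution with data $U_0$ exists on $[0,1)$, and Equation (\ref{CONV}) holds in $X$ along the times $1-2^{-2\alpha j}$. Continuous dependence extends it to all $t\to1$. Finally, the local $H^s$ solution, $s\geq2$, agrees with $U$ by uniqueness in $X$. It persists on $[0,1)$ by the standard energy estimate
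\begin{equation}\label{HS}
\frac{d}{dt}\|U\|_{H^s}^2\le C\big(1+\|U\|_{L^\infty}^2\big)\|U\|_{H^s}^2.
\end{equation}

\subsection{Boundedness Away from the Origin}
Equation (\ref{CONV}) shows that $0\in S_1$. The following proposition completes the proof of Theorem \ref{MAIN}.

\begin{proposition}
For every $r>0$, the solution $U$ is bounded on $\{|x|\geq3r\}\times[0,1)$.
\end{proposition}
\begin{proof}
The derivatives of order $k$ of the symbol of $e^{-\PP\A}\PP\dv$ are bounded by $C_k|\xi|^{1-k}e^{-c|\xi|^{2\alpha}}$. By dyadic decomposition and scaling, the kernel of $e^{-t\PP\A}\PP\dv$ is bounded by $C(|x|+t^{1/(2\alpha)})^{-4}$. We also use that, for $0\le p<1$ and $q\geq0$,
$$\int_0^t(t-\tau)^{-p}(1-\tau)^{-q}d\tau\le\begin{cases}C(1-t)^{1-p-q}&\text{if }p+q>1,\\ C&\text{if }p+q<1.\end{cases}$$

Let $0\le\zeta\le1$ be smooth, equal to $0$ for $|x|\le r$ and to $1$ for $|x|\geq2r$. Put $m(t)=\|\zeta U(t)\|_{L^\infty}$. By Equation (\ref{CONV}), $|U|\le C(1-t)^{-a}$ everywhere. Since $\bar U$ vanishes at infinity, $|U|\le\epsilon(t)(1-t)^{-a}$ for $|x|\geq r$, where $\epsilon(t)\to0$ as $t\to1$. We insert $\zeta(x)\le\zeta(x')+C|x-x'|^{7/8}$ into Equation (\ref{MILD}) and get
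$$m(t)\le C+C\int_0^t\frac{\epsilon(\tau)\,m(\tau)\,d\tau}{(t-\tau)^{\frac1{2\alpha}}(1-\tau)^a}+C\int_0^t\frac{d\tau}{(t-\tau)^{\frac1{16\alpha}}(1-\tau)^{2a}}.$$
The last integral is at most $C(1-t)^{-\beta}$, where $\beta=a-\frac7{16\alpha}>0$. Since $a+\frac1{2\alpha}=1$ and $\epsilon(t)\to0$, the middle term can be absorbed when we estimate $\sup_{\tau\le t}(1-\tau)^\beta m(\tau)$. Thus $m(t)\le C(1-t)^{-\beta}$.

For $|x|\geq3r$ we use Equation (\ref{MILD}) again and split the convolution at $|x'|=2r$:
$$|U(x,t)|\le C+C\int_0^t(t-\tau)^{-\frac1{2\alpha}}(1-\tau)^{-2\beta}d\tau+Cr^{-4}\int_0^t\|U(\tau)\|_{L^2}^2d\tau.$$
We have $2\beta<a$ because $2\alpha-1<7/4$, so the first integral is bounded. The second is bounded because the energy does not increase.
\end{proof}

\section{Technical Lemmas}
\subsection{Weighted Wiener Spaces}
\begin{lemma}\label{WIENER}
(a) Multiplication is bounded from $W^0_j\times W^0_k$ to $W^0_{j+k}$.

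(b) If $s'>s$, then $W^{s'}_{k+1}$ embeds compactly in $W^s_k$.

(c) If $f$ ranges over a bounded subset of $W$ and $g$ over a precompact subset of $W$, then $fg$ ranges over a precompact subset of $W^{-1/2}_0$.
\end{lemma}
\begin{proof}
For (a), distribute the derivatives of $\hat f*\hat g$ between the two factors and apply Young's inequality. Parts (b) and (c) follow from the Kolmogorov-Riesz criterion in $\xi$. In both cases the gap between the weights controls large $\xi$. Equicontinuity in $L^1$ comes from the extra derivative in (b), and from that of the functions $\hat g$ in (c).
\end{proof}
Directly from the definition, we also have $\partial_j:W^s_k\to W^{s-1}_k$ and $L:W^s_k\to W^{s-1}_{k-1}$.

\subsection{Functions of Large Charge}
\begin{lemma}\label{CHARGE}
Let $f\in W^s_k$ have charge $\ell$, where $3\le k\le\ell$. If $\sigma$ is homogeneous of degree $d$ and smooth away from the origin, then almost everywhere
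\begin{equation}\label{LEIB}
|\nabla^j(\sigma\hat f)|\le C|\xi|^d|\nabla^j\hat f|,\qquad j\le k.
\end{equation}
On functions of charge $\ell$, such multipliers of degree zero are bounded on $W^s_k$, and $\Lambda^{-1}$ is bounded from $W^s_k$ to $W^{s+2\alpha}_{k-3}$. If $\ell$ is large enough, then also
\begin{equation}\label{COMM}
\big|\nabla^j(|\xi|^{2\alpha}\hat f)-|\xi|^{2\alpha}\nabla^j\hat f\big|\le\tfrac12|\xi|^{2\alpha}|\nabla^j\hat f|,\qquad j\le\min(k,5).
\end{equation}
\end{lemma}
\begin{proof}
In the unitary frame $(\partial_1\pm i\partial_2)/\sqrt2,\ \partial_3$, each component $g$ of $\nabla^j\hat f$ has a definite charge, which is at least $\ell-j$. Thus $(\ell-j)|g|\le|\xi_1\partial_2g-\xi_2\partial_1g|\le|\xi||\nabla g|$. Summing squares gives the pointwise Hardy inequality
$$|\nabla^j\hat f|\le\frac{|\xi|}{\ell-j}|\nabla^{j+1}\hat f|,\qquad j<k.$$
With the Leibniz rule this proves Equation (\ref{LEIB}). It also proves Equation (\ref{COMM}), since each term in which a derivative falls on $|\xi|^{2\alpha}$ gains a factor $(\ell-4)^{-1}$.

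For $|\xi|\le1$, three more applications give $|\xi|^{-2\alpha}|\nabla^j\hat f|\le|\nabla^{j+3}\hat f|$. The mapping properties follow, because a point is removable for $W^{1,1}$ Sobolev functions on $\R^3$.
\end{proof}

\subsection{The Self-Similar Resolvent}
For $\re\nu>0$ define $G_\nu=\int_0^\infty S_\nu(\tau)\,d\tau$, where
$$\widehat{S_\nu(\tau)f}(\xi)=e^{-a\tau}\exp\big(-\nu(e^\tau-1)|\xi|^{2\alpha}\big)\,e^{\frac{3\tau}{2\alpha}}\hat f\big(e^{\frac\tau{2\alpha}}\xi\big).$$
These operators commute with rotations and with $\PP$, and they are real when $\nu$ is real.

\begin{lemma}\label{RES}
The operator $G_\nu:W^{-2\alpha}_0\to W$ is holomorphic in $\nu$, and
\begin{equation}\label{GBOUND}
\|G_\nu F\|\le C\int\frac{|\hat F(\xi)|}{1+\re\nu\,|\xi|^{2\alpha}}\,d\xi.
\end{equation}
In particular $\|G_\nu\partial_jf\|\le C(\re\nu)^{-1/(2\alpha)}\|f\|$. We have $(\nu\Lambda+L)G_\nu F=F$ for $F\in W^{-2\alpha}_0$, and $G_\nu(\nu\Lambda+L)g=g$ for $g\in W^1_1$. For $\mu>0$ the operators $\mu G_\mu\Lambda$ are uniformly bounded on $W$, and they converge strongly to the identity as $\mu\to\infty$.
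\end{lemma}
\begin{proof}
After a change of variables in $\xi$, Equation (\ref{GBOUND}) reduces to the elementary bound
$$\int_0^\infty e^{-a\tau-x(1-e^{-\tau})}d\tau\le\frac C{1+x},\qquad x\geq0.$$
Holomorphy follows from Morera's theorem. If $\hat g\in C_c^\infty(\R^3)$, differentiating the formula shows that
$$-\partial_\tau S_\nu(\tau)g=(\nu\Lambda+L)S_\nu(\tau)g=S_\nu(\tau)(\nu\Lambda+L)g.$$
We integrate in $\tau$ and extend the two identities by density. The uniform bound on $\mu G_\mu\Lambda$ is a case of Equation (\ref{GBOUND}). For $g$ in the dense subspace $W^1_1$ we have $\mu G_\mu\Lambda g=g-G_\mu Lg$, and $G_\mu Lg\to0$ by dominated convergence.
\end{proof}

\begin{lemma}\label{EXPAND}
Let $\re\nu\geq b_0>0$ and $|\nu|\geq1$. If $F\in W^{-1}_k$ has charge $\ell$ and $16\le k\le\ell$, then $\nu G_\nu F=F_1+F_2$, where both terms have charge $\ell$ and
$$\|F_1\|_{1,k-16}+|\nu|^3\|F_2\|\le C(b_0)\|F\|_{-1,k}.$$
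\end{lemma}
\begin{proof}
By Lemma \ref{CHARGE}, for $4\le j\le\ell$ we have $\Lambda^{-1}:W^{-1}_j\to W^1_{j-3}$ and $L\Lambda^{-1}:W^{-1}_j\to W^{-1}_{j-4}$ on functions of charge $\ell$. Lemma \ref{RES}, applied to $g=\Lambda^{-1}F$, gives $\nu G_\nu F=\Lambda^{-1}F-G_\nu L\Lambda^{-1}F$. Using this identity four times, we get
$$\nu G_\nu F=\sum_{j=0}^3(-\nu)^{-j}\Lambda^{-1}(L\Lambda^{-1})^jF+\nu^{-3}G_\nu(L\Lambda^{-1})^4F.$$
The sum is $F_1$. The remainder is $F_2$, which we bound by Equation (\ref{GBOUND}).
\end{proof}

\subsection{The Choice of $\phi$}
\begin{lemma}\label{SEED}
There is a nonzero $\phi\in C_c^\infty$ of charge $\ell$, supported away from the axis, such that $\mathcal P\Lambda^{-1}\phi$ does not vanish on $\operatorname{supp}\phi$.
\end{lemma}
\begin{proof}
The second component of $\Rz^\perp\Rz_-^\ell\Lambda^{-1}$ has the even symbol
$$\sigma(\xi)=i^{\ell+1}\xi_1(\xi_1-i\xi_2)^\ell|\xi|^{-\ell-1-2\alpha}.$$
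Its kernel $k$ is even, homogeneous of degree $2\alpha-3$, and smooth away from the origin. For $y=(\rho,0,y_3)$ and $y'=(\rho',0,y_3')$ near $e_1$, put
$$H(y,y')=\int_{-\pi}^\pi k(y-O_\theta y')e^{i\ell\theta}d\theta.$$
If $\phi=e^{i\ell\theta}\chi(\rho,y_3)$, the swirl component of $\mathcal P\Lambda^{-1}\phi$ at $y$ equals $\int\re H(y,y')\chi(\rho',y_3')\rho'\,d\rho'dy_3'$. It therefore suffices to show that $\re H$ has a strict constant sign for $y\neq y'$ near $e_1$; we then take $\chi\geq0$ with small support. Note that $|y-O_\theta y'|^2\geq r^2+c\theta^2$, where $r=|y-y'|$.

Suppose $\alpha=1$. Then $k(e_2)$ is a positive multiple of the integral of $\sigma$ over the unit circle in the plane $\xi_2=0$. On that circle $\sigma=i^{\ell+1}\xi_1^{\ell+1}$, so $k(e_2)$ is real and nonzero. For $Cr\le|\theta|\le c$ the integrand equals $k(e_2)/(\rho'|\theta|)+O(1+r\theta^{-2})$, and the other angles contribute $O(1)$. Hence
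$$H=2k(e_2)(\rho')^{-1}\log(1/r)+O(1),$$
which suffices.

Suppose $1<\alpha<5/4$. Then $k$ is uniformly integrable along the circle, so $H$ is continuous. We compute $H(e_1,e_1)$ by Fourier inversion, with a Gaussian regularization. Put $t=(\xi_1^2+\xi_2^2)^{1/2}$. The two angular integrals produce $2\pi(-i)^\ell J_\ell(t)$ and $2\pi iJ_1(t)$, so that
$$H(e_1,e_1)=-\frac1{2\pi}\int_0^\infty\!\!\int_\R\frac{t^{\ell+2}J_1(t)J_\ell(t)}{|\xi|^{\ell+1+2\alpha}}\,d\xi_3\,dt=-C\int_0^\infty t^{2-2\alpha}J_1(t)J_\ell(t)\,dt$$
with $C>0$. These integrals converge absolutely. By the Weber-Schafheitlin formula (Section 13.41 of \cite{W}), the last one equals
$$\frac{2^{2-2\alpha}\,\Gamma(2\alpha-2)\,\Gamma(\frac\ell2+2-\alpha)}{\Gamma(\alpha+\frac\ell2-1)\,\Gamma(\alpha+\frac\ell2)\,\Gamma(\alpha-\frac\ell2)}.$$
This is nonzero, because $\ell$ is odd and so $\alpha-\frac\ell2$ is not an integer.
\end{proof}

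\subsection{The Critical Exponent}
The argument of Lions \cite{Li} applies to every viscosity tensor.

\begin{proposition}\label{LIONS}
If $\alpha\geq5/4$, every solution of Equation (\ref{SYS}) with Schwartz initial data is smooth for all time.
\end{proposition}
\begin{proof}
By Equation (\ref{POS}), the energy identity bounds $\int_0^T\|U\|_{H^\alpha}^2dt$ on any finite interval of existence. Pairing the equation with $-\Delta U$ and using the H\"older and Sobolev inequalities, we get
\begin{align*}
\frac12\frac d{dt}\|\nabla U\|_{L^2}^2+c\|\nabla U\|_{\dot H^\alpha}^2&\le\|\nabla U\|_{L^2}\|\nabla U\|_{L^{12/5}}\|\nabla U\|_{L^{12}}\\
&\le C\|\nabla U\|_{L^2}\|U\|_{H^\alpha}\|\nabla U\|_{H^\alpha}.
\end{align*}
The inequalities of Young and Gr\"onwall now bound $U$ in $L^2(0,T;H^{1+\alpha})\subset L^2(0,T;L^\infty)$. By Equation (\ref{HS}), the solution continues past $T$.
\end{proof}

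\end{document}
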